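\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}\newcommand{\hs}{\mathrm{hs}}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}
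\DeclareMathOperator{\Ht}{Ht}\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\SL}{SL}

\title{Bundles on elliptic curves and the average rank of\\ Jacobians of plane quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an integral binary quartic form $q$ of non-zero discriminant. We prove that the Jacobians of the smooth plane quartics $f(x,y,z)=0$ with $f(x,y,0)=q$, ordered by height, have bounded average Mordell--Weil rank, and that their 2-Selmer rank has an exponentially decaying tail. Every smooth plane quartic over $\Q$ lies in such a family, and no rational point is assumed. The proof realizes Selmer elements as equivariant $E_7$-bundles on an elliptic curve, and counts these bundles using Hecke modifications.
\end{abstract}

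\tableofcontents

\section*{Introduction}

\paragraph*{Motivation.}
Is the rank of the Jacobian of a plane quartic over $\Q$ bounded on average? The analogous statement was proved for elliptic curves by Bhargava and Shankar \cite{BS15}, and for hyperelliptic curves with a marked point in \cite{BG13,SW18}. These proofs identify 2-Selmer elements with orbits in a linear representation, and then count lattice points.

With such applications in view, Thorne \cite{Tho16} constructed orbit spaces for plane quartics with a marked rational point. They are linear when the point is a flex or a hyperflex. In those two cases Laga \cite{Lag22,Lag24}, building on \cite{Tho15,RT18}, bounded the average size of the 2-Selmer group. He did the same for the deformation family of every simple curve singularity of positive genus. The more recent papers \cite{LR25,BSW26} also work with linear representations.

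The generic plane quartic has no rational point, so these results do not apply to it. In this paper we dispense with the marked point. This takes us from simple singularities to a simple elliptic singularity, and from representations to moduli stacks of bundles.

\paragraph*{Description of main results.}
Let $q\in\Z[x,y]$ be a binary quartic form of non-zero discriminant. Let $\mathcal F_q$ be the set of integral ternary quartic forms
\[ f=q(x,y)+\sum_{k\geq1}a_{ijk}\,x^iy^jz^k \]
which define smooth curves, and put $\hgt f=\max|a_{ijk}|^{1/k}$. The number of $f\in\mathcal F_q$ with $\hgt f\le X$ is asymptotic to a constant times $X^{20}$. We write $J_f$ for the Jacobian of the curve $f=0$.

\begin{introtheorem}\label{thm_main}
For every $q$ there is $\delta>0$ such that, for all $X,t\geq1$,
\[ \#\{f\in\mathcal F_q:\hgt f\le X,\ \#\Sel_2J_f\geq t\}\ll_q X^{20}\,t^{-\delta}. \]
In particular, when $\mathcal F_q$ is ordered by height, the rank of $J_f(\Q)$ is bounded on average, as is each of its powers.
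\end{introtheorem}

Every non-hyperelliptic curve of genus 3 over $\Q$ occurs in some $\mathcal F_q$: take $z=0$ to be any rational line transverse to its canonical model. By \cite{DGH21}, a curve of genus 3 over $\Q$ has at most $c^{1+\mathrm{rank}}$ rational points, for an absolute constant $c$. So the proportion of $f\in\mathcal F_q$ with at least $t$ rational points is also bounded by a negative power of $t$.

Theorem \ref{thm_main} rests on a parametrization and a count. Let $E$ be the Jacobian of the curve $w^2=q(x,y)$. Let $\cM^\theta$ be the stack of adjoint $E_7$-bundles on $E$, equivariant for $[-1]$, on which $[-1]$ acts at each fixed point by a stable involution. (The precise definition is in \S\ref{sec_bundles}.) For general $f$ we construct a rational point of $\cM^\theta$ with automorphism group $J_f[2]$. Twisting it embeds $\Sel_2J_f$ in the set of isomorphism classes of $\cM^\theta(\Q)$.

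\begin{introtheorem}[Theorem \ref{thm_count}, informally]
The admissible rational points of $\cM^\theta$ of anticanonical height at most $Y$ have total mass $O(Y)$.
\end{introtheorem}

For general $f$, admissibility excludes only a bounded number of Selmer elements.

\paragraph*{Methods.}
The del Pezzo surface $w^2=f$ defines a torus bundle on $E$. This construction is well known; see \cite{Loo76,Mer82,FMW98}. Thorne's form \cite{Tho16} of a construction of Lurie \cite{Lur01} embeds the torus in a group of type $E_7$ with involution, using only the theta group of $J_f$. Combining the two gives our bundle. To obtain integral models we borrow two ideas from Laga \cite{Lag24}: extension across the nodal locus, and the constancy of torsors along affine lines.

The main new ingredient is the count. We regard a point of $\cM^\theta$ as a bundle on $\PP^1=E/\{\pm1\}$ with parahoric structure at four points. One of these points is rational, and a Hecke modification removes the structure there. What remains is a bundle on an orbifold line with three orbifold points. Such bundles have no continuous moduli, so they can be counted with Tamagawa measures.

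The analogue of the cusp of a fundamental domain is the set of bundles whose fibre at the origin is a very unstable lattice. We modify such a bundle repeatedly along short vectors, following the numbers game on the affine $E_7$ diagram \cite{Moz90,GSS12}. This never increases our upper bound by much. The first step decreases it substantially, unless the bundle carries many nilpotent Higgs fields. The argument which shows that the global nilpotent cone is isotropic \cite{Lau88,Gin01} then shows that these exceptions are bounded in number for each curve.

\paragraph*{Other remarks.}
Theorem \ref{thm_main} is unconditional, and its proof uses no computer calculation. It has two limitations. First, we bound the average of a small power of $\#\Sel_2J_f$, and not that of $\#\Sel_2J_f$ itself. Second, the constants depend on $q$. We do not treat the ordering in which all fifteen coefficients of $f$ grow at the same rate.

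\paragraph*{Organization of this paper.}
Section \ref{sec_background} collects facts about lattices, homogeneous spaces and parahoric bundles. Section \ref{sec_count} proves the counting theorem, and makes no reference to quartics. Section \ref{sec_quartics} attaches bundles to Selmer elements and deduces Theorem \ref{thm_main}.

\paragraph*{Notation.}
We write $\A$ for the adeles of $\Q$. The letters $c,C$ denote positive constants which may change from line to line. Implied constants may depend on all data that have been fixed.

Let $H$ be the split adjoint group of type $E_7$, with Lie algebra $\fh$ and simple roots $\alpha_1,\dots,\alpha_7$ numbered as in Bourbaki. Let $\alpha_0$ be the lowest root, and $I=\{0,\dots,7\}$. Let $\theta=\varpi_2^\vee(-1)$. It represents the unique geometric class of involutions of trace $-7$ on $\fh$. The group $K=(H^\theta)^\circ$ has Lie algebra $\mathfrak{sl}_8$. Since $H=\mathrm{Aut}(\fh)$, we identify an $H$-torsor with its adjoint bundle of Lie algebras, and call it simply a \emph{bundle}.

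\section{Background}\label{sec_background}

\subsection{Lattices and metrics}

For a Euclidean lattice $N$, put $\deg N=-\log\covol N$, and let $\nu(N)$ be the number of its vectors of length at most 1. If $\lambda_j$ are the successive minima, then Minkowski's theorems give
\begin{equation}\label{eq_mink}
e^{\deg N}\asymp\prod_j\lambda_j^{-1},\qquad \nu(N)\asymp\prod_j\max(1,\lambda_j^{-1}).
\end{equation}

Let a semisimple $\Q$-group $G$ act on a quasi-projective variety $Z$. By a \emph{pair} we mean $(z,g)\in Z(\Q)\times G(\A)$ such that $g^{-1}z$ lies in a fixed compact set $\Omega\subset Z(\A)$. The \emph{mass} of a $G(\Q)$-invariant set $\Xi$ of pairs is
\[ \int_{G(\Q)\backslash G(\A)}\#\{z:(z,g)\in\Xi\}\,dg, \]
where $dg$ is Tamagawa measure.

We give each equivariant vector bundle $\mathcal V$ on $Z$ an adelic metric. This means a continuous family of Euclidean norms over $Z(\R)$ and locally constant families of lattices over the $Z(\Q_p)$, coming from an integral model for almost all $p$. Given a pair $(z,g)$, we transport these from $g^{-1}z$ and obtain a Euclidean lattice in $\mathcal V_z$. We denote it by $\mathcal V_z$ too. By compactness of $\Omega$, an equivariant morphism of bundles induces maps of lattices with bounded norms and denominators. In particular, changing the metric changes $\deg\mathcal V_z$ and $\log\nu(\mathcal V_z)$ by $O(1)$.

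We also use the elementary fact that, for a morphism with finite fibres, the height of a point is bounded by a fixed power of the height of its image, up to a constant.

\subsection{Homogeneous spaces}\label{sec_homog}

Let $O$ be a homogeneous space for $G$ with connected stabilizers. A metric on its tangent bundle gives measures $\mu_v$ on $O(\Q_v)$. Let $A$ be the stabilizer of a rational point, and let $S$ be a finite set of places, containing $\infty$, outside which all these data have good reduction. Let $L_p$ be the local factor at $s=1$ of the Artin $L$-function of $X^*(A_{\overline\Q})$. Let $L^S$ be the leading coefficient at $s=1$ of the partial $L$-function. Lang's theorem gives $L_p^{-1}\mu_p(O(\Z_p))=1+O(p^{-2})$ for $p\notin S$. Put
\[ \mu=\prod_{v\in S}\mu_v\prod_{p\notin S}L_p^{-1}\mu_p. \]

We use Weil's integration formula \cite[Ch.~II]{Wei82} in the following form. Each fibre of the map
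\[ G(\Q)\backslash(O(\Q)\times G(\A))\to O(\A),\qquad (z,g)\mapsto g^{-1}z, \]
is a union of spaces $A(\Q)\backslash A(\A)$, indexed by everywhere locally trivial classes in $H^1(\Q,A)$. Divide each such space into \emph{slabs}, on which $\log|\chi|$ varies in a unit interval for each $\chi$ in a basis of the rational characters of $A$. Then mass is computed by integrating against $\mu$, and the slab through $(z,g)$ has measure
\begin{equation}\label{eq_weil}
\ll L^S\exp(\deg T_zO).
\end{equation}
Here we have used that the Tamagawa number of $A$ and the number of locally trivial classes are bounded in terms of $\dim A$ \cite{San81,Kot88}. The implied constants depend only on $G$.

\begin{lemma}\label{lem_nondiv}
Let $A$ be a $\Q$-group of type $D_4$, and let $R$ be a representation of $A$ with a Euclidean lattice. Let $\rho$ be the minimum of $\covol(R')^{1/\dim R'}$ over non-zero subrepresentations $R'$. Then the proportion of $a\in A(\Q)\backslash A(\A)$ for which the translated lattice has a non-zero vector of length less than $\epsilon\rho$ is $O(\epsilon^c)$. The constants depend only on $\dim R$.
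\end{lemma}

\begin{proof}
Rescale so that $\rho=1$, and fix $p=3$. The algebra $\operatorname{Lie}A\otimes\Q_p$ is simple and isotropic, so it has a basis of nilpotent elements $N_j$. Put $a(x)=\prod_j\exp(x_jN_j)$ for $x\in\Q_p^{28}$.

We apply \cite[Theorem 9.3]{KT07}. For a polynomial family of $\Z[1/p]$-lattices of bounded degree, it says the following. If every rational subspace has covolume at least 1 somewhere on a ball, then the proportion of that ball on which there is a non-zero vector of content less than $\epsilon$ is $O(\epsilon^c)$.

Consider the translates by $a\,a(x)$, with $a$ fixed. Subrepresentations have constant covolume, which is at least 1. Only finitely many other subspaces have covolume less than 1 at $x=0$, and their covolumes are unbounded in $x$. So the hypothesis holds on all large balls. Now integrate over $a$, using Fatou's lemma and the invariance of Haar measure.
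\end{proof}

\subsection{Bundles with parahoric structure}\label{sec_bundles}

Let $E:v^2=F(u)$ be an elliptic curve over $\Q$ with origin $o$. Let $\cP$ be the $u$-line with orbifold points of order 2 at the three roots of $F$. Let $\cM^\hs$ be the stack of bundles on $\cP$ on which the isotropy group at each orbifold point acts with trace $-7$.

For $J\subsetneq I$, define $\cM_J$ in the same way, but replace $H$ at $u=\infty$ by the standard connected parahoric group scheme of type $J$. Thus $\cM^\hs=\cM_{I\smallsetminus\{0\}}$. Put $\cM^\theta=\cM_{I\smallsetminus\{2\}}$. We recall some standard facts \cite{Hei10,BaS15}.

\begin{itemize}
\item Each $\cM_J$ is smooth and locally of finite type. Its tangent complex is the cohomology of the parahoric adjoint bundle, shifted by one.
\item The map $\cM_\varnothing\to\cM_J$ is smooth and projective. Its fibre is the flag variety of the reductive quotient of the parahoric group.
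\item In particular, $\pi_i:\cM_\varnothing\to\cM_{\{i\}}$ has fibre $\PP^1$. There are line bundles $T_\alpha$ on $\cM_\varnothing$, depending additively on $\alpha$ in the root lattice, such that $T_{\alpha_i}$ is the relative tangent bundle of $\pi_i$ for all $i\in I$. The degree of $T_\alpha$ on a fibre of $\pi_i$ is $\langle\alpha,\alpha_i^\vee\rangle$.
\item A point of $\cM^\theta$ is a $[-1]$-equivariant bundle $\cE$ on $E$, with trace $-7$ at all four fixed points, together with a reduction from $H^\theta$ to $K$ at $o$. A lift to $\cM_\varnothing$ is a Borel subalgebra of the fixed algebra $\fk\subset\cE_o$. We call such a lift a \emph{flag}.
\end{itemize}
By Riemann--Roch, $\dim\cM^\theta=4\cdot35-133=7$.

\begin{proposition}\label{prop_hs}
Over $\overline\Q$, the following hold.
\begin{enumerate}
\item Each quasi-compact open substack of $\cM^\hs$ has finitely many points. The component groups of their automorphism groups are 2-groups.
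\item The stack $\cM^\hs$ is irreducible, and hence so is each $\cM_J$. The open point of $\cM^\hs$ is a bundle
\begin{equation}\label{eq_open}
(\fa\otimes\cO)\oplus\bigoplus_{j=1}^3(\fh_j\otimes\mathcal L_j).
\end{equation}
Here $\fa=\mathfrak{so}_8$, the $\fh_j$ are its three irreducible representations of dimension 35, and the $\mathcal L_j$ are the line bundles of order 2 on $\cP$. We have $[\fh_j,\fh_j]=\fa$.
\item The universal \'etale cover of the open point extends to a finite \'etale cover of $\cM^\hs$. On this cover, the complement of the open point contains exactly one irreducible divisor $D$, and the canonical bundle is $\cO(-kD)$ with $k\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\cP=[\PP^1/V]$ with $V=(\Z/2)^2$. A bounded family of bundles on $\PP^1$ contains finitely many isomorphism classes, and their automorphism groups are connected. Each has finitely many $V$-equivariant structures up to isomorphism, because $V$ is finite. The fixed group of an involution of a connected linear group has component group a 2-group. Applying this twice proves (1).

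Let $V$ act on $\fh$ through a Chevalley involution and $\rho^\vee(-1)$. All three involutions have trace $-7$, so the eigenspaces have dimensions $28,35,35,35$. The fixed algebra is a symmetric subalgebra of $\mathfrak{sl}_8$ of dimension 28, hence is $\mathfrak{so}_8$. The trivial bundle on $\PP^1$ with this action gives \eqref{eq_open}. It has $H^1=0$, so it is an open point. In the simply connected group $H^{\rm sc}$ we have
\[ (H^{\rm sc})^V=\{h\in\SL_8:hh^t=\pm1\}/\mu_2=\mathrm{PSO}_8\times Z(H^{\rm sc}). \]

Let $\mathcal G$ be the group scheme on the $u$-line obtained by taking $V$-invariants in the Weil restriction of $H^{\rm sc}\times\PP^1$. Its fibres are connected and have no non-trivial characters. By \cite[Theorems 2 and 3]{Hei10}, $\Bun_{\mathcal G}$ is connected and has Picard group $\Z$.

The obstruction to lifting a bundle to a torsor under the twisted form of $H^{\rm sc}$ lies in $H^2(\cP,\mu_2)=\Pic(\cP)/2\cong(\Z/2)^3$. It is detected at the three orbifold points, so it vanishes on $\cM^\hs$. The local type of a lift is unique, because $H^\theta$ has two components. Thus $\Bun_{\mathcal G}\to\cM^\hs$ is a $\mu_2$-gerbe over a finite \'etale cover. This proves irreducibility. The open point of the cover has connected automorphism group $\mathrm{PSO}_8$, so this is the cover in (3).

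Units on the open point are constant. The boundary divisors are therefore independent in the Picard group, so there is at most one. The canonical bundle is trivial on the open point. It is not trivial globally: its inverse has degree $2-\langle2\rho,\alpha_0^\vee\rangle=36$ on a fibre of $\pi_0$. This proves (3).
\end{proof}

Let $\cE$ be a geometric point of $\cM^\theta$. By a \emph{Higgs field} we mean a $[-1]$-invariant section of $\cE\otimes\Omega^1_E(o)$. Its residue lies in $\fk$. Call a maximal parabolic subalgebra $\fp\subset\fk$, with nilradical $\fn_\fp$, \emph{special} if there is a vector space $U$ of Higgs fields such that
\begin{itemize}
\item $\Res U\supset\fn_\fp$, and
\item the operators $\operatorname{ad}(\phi/du)$, for $\phi\in U$, generate a nilpotent associative algebra.
\end{itemize}
This is a constructible condition in families.

\begin{lemma}\label{lem_special}
There are only finitely many special $\fp\subset\fk$.
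\end{lemma}

\begin{proof}
Otherwise there is a curve of them. Extend scalars to an algebraic closure of its function field, with a non-zero derivation $\partial$. We obtain a special $\fp$ with $\partial\fp\ne0$ in $\fk/\fp$, while $\cE$ is constant.

The corresponding space $U$ lies in the nilradical of a Borel subalgebra over the function field of the $u$-line, since this field is $C_1$. That subalgebra extends to an invariant Borel subbundle $\mathfrak b\subset\cE$. Differentiating it gives an invariant section $\xi\in H^0(E,\cE/\mathfrak b)$.

For $\phi\in U$, the Killing pairing $(\phi,\xi)$ is a 1-form on $E$ with at most a simple pole, at $o$. Its residue vanishes, so $\xi(o)$ is orthogonal to $\fn_\fp$. Now $\mathfrak b_o\cap\fk$ is a Borel subalgebra of $\fk$ whose nilradical contains $\fn_\fp$. It is therefore contained in $\fp$, and $\partial\fp$ is the image of $\xi(o)$ in $\fk/\fp$. This space is dual to $\fn_\fp$, so $\partial\fp=0$, a contradiction.
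\end{proof}

\section{Counting bundles}\label{sec_count}

Fix a quasi-compact open substack $\cU\subset\cM^\theta$. We will modify points of $\cU$ by moving at most $n_0$ times in fibres of the maps $\cM_\varnothing\to\cM_J$. Here $n_0$ is an absolute constant, determined in \S\ref{sec_cusp}. Choose quasi-compact open substacks $\cU_J\subset\cM_J$ containing every point that can be reached in this way. Choose $n$ so large that:
\begin{itemize}
\item $\cE(\infty)\subset\cE'(n\infty)$ whenever $\cE,\cE'\in\cU^\hs$ are reached from the same point of $\cU$;
\item for $\cE\in\cU^\hs$, the direct image of $\cE(n\infty)$ on $\PP^1$ is globally generated.
\end{itemize}

Next choose distinct $u_1,\dots,u_m\in\Q$ with $F(u_j)\neq0$, and $\Q$-forms $H_1,\dots,H_m$ of $H$. Put $G=\prod H_j$ and $\fg=\operatorname{Lie}G$. Let $Z_J\to\cU_J$ be the $G$-torsor of isomorphisms $\cE_{u_j}\cong\operatorname{Lie}H_j$. For large $m$ it is a smooth quasi-projective variety, as usual for bundles with enough level structure (compare \cite[Lemma 3.1]{Var04}). The forgetful maps between the $Z_J$ are $G$-equivariant.

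All sections and rational functions used below have poles bounded independently of $m$. We take $m$ so large that they are determined by their values at the $u_j$, even after a bounded number of the $u_j$ are omitted. Their lengths can then be measured by these values. In particular, for $z\in Z^\hs$ we regard
\[ R_z=H^0(\cP,\cE(n\infty)) \]
as a subspace of $\fg$. For large $m$ this subspace determines $z$.

For a pair $(z,g)$ on any $Z_J$, let $N_z\subset T_z^*Z_J$ be the conormal space of the $G$-orbit of $z$. Put
\[ \Ht(z,g)=\exp(\deg T_zZ_J),\qquad \Phi(z,g)=\log\Ht(z,g)+\log\nu(N_z). \]
Fix $C_0>0$. We call $g$ \emph{$Y$-moderate} if the lattice it defines in $\fg$ has no non-zero vector of length less than $Y^{-C_0}$. We call a point $z\in Z^\theta(\Q)$, with bundle $\cE$, \emph{admissible} if:
\begin{enumerate}
\item[(a)] every element of $H^0(E,\cE)$ is semisimple;
\item[(b)] $z$ has a rational flag, and its generic flag maps to the open point of $\cM^\hs$;
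\item[(c)] no special parabolic subalgebra of $\fk$ is defined over $\Q$.
\end{enumerate}

\begin{theorem}\label{thm_count}
Fix a compact set $\Omega$ of adelic points of the part of $Z^\theta$ above $\cU$. For $Y\geq2$, the pairs $(z,g)$ with $z$ admissible, $g$ $Y$-moderate and $\Ht(z,g)\le Y$ have mass $O(Y)$.
\end{theorem}

The forgetful maps are proper and are used a bounded number of times. So all pairs arising in the proof lie over fixed compact subsets of the $Z_J(\A)$.

\subsection{Bundles on the orbifold line}

\begin{proposition}\label{prop_strata}
Let $O\subset Z^\hs$ be a $G$-orbit and let $\epsilon>0$. The pairs with $z\in O$, $g$ $Y$-moderate, $\Ht(z,g)\ll Y$ and $\exp(\deg T_zO)\le Y'$ have mass $O_\epsilon(Y'Y^\epsilon)$.
\end{proposition}

\begin{proof}
Fix a large finite set $S$ of places outside which $Z^\hs$, $O$ and its stabilizers spread out. By reduction theory, each pair in question is $G(\Q)$-equivalent to one for which $g$ is integral outside $S$ and of size $Y^{O(1)}$ at $S$. Since $\det R_z\cong\det R\Gamma(\cP,\cE)$, we have $\covol R_z\asymp\Ht(z,g)$. Thus the subspace $R_z\subset\fg$ has height $Y^{O(1)}$, and so does $z$.

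Let $d$ be the product of the primes $p\notin S$ at which $g_p^{-1}z$ reduces to a point outside $O$. We have shown that $d\le Y^{O(1)}$. Fix $d$.

Choose a rational point of $O$, with stabilizer $A_1$. The map $G/A_1^\circ\to O$ is a torsor under the 2-group $\pi_0(A_1)$. Each of our points $z$ lifts to a twist $\widetilde O$ of this torsor which is unramified outside $S$ and $d$. There are $O(C^{\omega(d)})$ such twists, where $\omega(d)$ is the number of prime factors of $d$. Indeed, over a fixed number field, the Galois group of the maximal pro-2 extension with this ramification has $O(1+\omega(d))$ generators. We apply \S\ref{sec_homog} to each $\widetilde O$, adding the primes dividing $d$ to $S$, and estimate the three factors which occur.

First consider the local volumes. A subvariety of dimension $e$ and bounded degree has volume $O(p^{-e})$ in each residue disc, as one sees by projecting to coordinate planes. For $e=\dim O$, the boundary of $O$ has $O(p^{e-1})$ points modulo $p$. So each $p\mid d$ contributes $O(1/p)$. The same projections show that the volumes at $S$ are bounded. The relevant subset of $\widetilde O(\A)$ therefore has $\mu$-measure $O(C^{\omega(d)}/d)$.

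Second, the $L$-value in \eqref{eq_weil} is $O(Y^\epsilon)$. This follows from Artin induction and the Brauer--Siegel theorem.

Third, we count slabs. Filter $\fg$ by the successive invariants of the unipotent radical of the stabilizer $A$. Refine this filtration by the weights of the maximal split central torus of the reductive quotient. The characters of $A$ on the determinants of the steps span the rational characters of $A$ over $\Q$. These subspaces are determined by $z$ up to finitely many choices, so their degrees are $O(\log Y)$. Translation by $a\in A(\A)$ changes each degree by the corresponding $\log|\chi(a)|$. Hence only $(\log Y)^{O(1)}$ slabs occur.

The mass for given $d$ is thus $O(Y'Y^\epsilon C^{\omega(d)}/d)$. Summing over $d\le Y^{O(1)}$ gives the result.
\end{proof}

On the open orbit we need a bound without the factor $Y^\epsilon$, and we need to know that short sections are rare.

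\begin{proposition}\label{prop_open}
Let $O\subset Z^\hs$ be the open orbit.
\begin{enumerate}
\item For every $Y>0$, the pairs with $z\in O$ and $\Ht(z,g)\le Y$ have mass $O(Y)$.
\item There is $c_1>0$ such that, for $Y\geq1$, those for which $R_z$ also has a non-zero vector of length at most $Y^{c_1}$ have mass $O(Y^{1-c_1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Proposition \ref{prop_hs}(3) and the Chevalley--Weil theorem, our points lift to finitely many twists $\widetilde O\subset\widetilde Z$ of an \'etale cover. The stabilizers on $\widetilde O$ are connected and semisimple. Let $\omega$ be an invariant volume form on $\widetilde O$. Then $\Ht(z,g)=\prod_v\|\omega\|_v$, evaluated at $g^{-1}z$. By \eqref{eq_weil}, it suffices to show that $\mu\{t\le\log\Ht\le t+1\}$ is bounded independently of $t\in\R$.

The form $\omega$ has divisor $-kD$, where $D$ is geometrically irreducible. By the Lang--Weil estimates, for large $p$ the image under $\log\|\omega\|_p$ of the measure $\mu_p$ on $\widetilde Z(\Z_p)$ is at most
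\[ \delta_0+p^{-1}\delta_{k\log p}+(\text{a positive measure of mass }O(p^{-3/2})). \]
Each remaining place contributes a finite measure. So the image of $\mu$ under $\log\Ht$ is bounded by the convolution of $\sum_{d\geq1}d^{-1}\delta_{k\log d}$ with a finite measure. Since $k\neq0$, this is bounded on unit intervals.

(2) Let $A$ be the identity component of the stabilizer of $z$, with Lie algebra $\fa=H^0(\cP,\cE)\subset R_z$. Define $\rho$ as in Lemma \ref{lem_nondiv}, for the representation $R_z$, and put $T=\max(2,\rho)$. We claim that
\begin{equation}\label{eq_claim}
\Ht(z,g)\le T^{O(1)}.
\end{equation}
Granting this, Lemma \ref{lem_nondiv} and (1) give the required bound for the pairs with $\Ht\geq Y^{1/2}$. The others are negligible by (1).

Let $R'\subset R_z$ attain the minimum $\rho$. Translating $g$ by $A(\A)$ changes neither $\rho$ nor $\Ht$. By Lemma \ref{lem_nondiv} applied to $R'$, and by \eqref{eq_mink}, we may therefore assume that $R'$ has a basis $\phi_l$ of lattice vectors of length $O(T)$.

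Let $\fs$ be the $\Q(u)$-span of $R'+[R',R']$. It is a sum of components of \eqref{eq_open}, it contains $\fa$, and it is a form of $\mathfrak{so}_8$, $\mathfrak{sl}_8$ or $\fh$. We assert that
\begin{equation}\label{eq_stab}
\fa=\{\xi\in\fs:[\xi,R']\subset R'\}.
\end{equation}
The right side is a Lie algebra over $\Q$ containing $\fa$. It is finite-dimensional, since $R'$ generates $\fs$ and $\fs$ has trivial centre. Over $\overline\Q$ it is thus a sum of spaces $\fa\otimes h$ and $\fh_j\otimes h$, where $h$ is a rational function on the cover $\PP^1\to\cP$. If it contains such a space, then it contains $\fa\otimes h^{2r}$ for all $r\geq1$. So $h$ is constant. This excludes $\fh_j\otimes h$, since there $V$ acts non-trivially on $h$, and proves \eqref{eq_stab}.

Choose a basis $\psi_j$ of $\fs$ from among the $\phi_l$ and their brackets. The Killing pairings $(\psi_i,\psi_j)$, $(\psi_i,\phi_l)$ and $(\psi_i,[\psi_j,\phi_l])$ are polynomials in $u$ of degree at most $5n$. Their values at $u_1,\dots,u_m$ show that they have height $T^{O(1)}$.

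An element $\xi\in\fa$ is determined by the polynomials $(\xi,\psi_j)$, which have degree at most $2n$. By \eqref{eq_stab}, the tuples of polynomials that occur are cut out by linear equations of height $T^{O(1)}$. Hence $\fa$ has a basis of elements $d(u)^{-1}\sum c_j(u)\psi_j$, where $d=\det(\psi_i,\psi_j)$ and the $c_j$ are polynomials of bounded degree and height $T^{O(1)}$. Evaluating at those $u_j$ where $d$ does not vanish gives $\covol\fa\le T^{O(1)}$.

It remains to compare $\Ht$ with $\covol\fa$. Let $\overline O$ be the closure of the graph of $z\mapsto\fa$ in $Z^\hs\times\mathrm{Gr}(28,\fg)$. The discriminant of the Killing form of $\fa$ is an invariant section $\delta$ of $(\det\fa)^{-2}$ on $\overline O$.

This section vanishes on $\overline O\smallsetminus O$. For suppose that $\fa$ remains semisimple in a one-parameter degeneration. Then the isotypic decomposition \eqref{eq_open} extends to the special fibre. The line bundles do not change, because $\Pic\cP$ is discrete. So the special fibre has $H^1=0$, and lies in $O$.

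Now let $\omega$ be a non-zero invariant pluricanonical form on $O$. For large $r$, the section $\delta^r\omega$ is regular on $\overline O$. Taking the product of its norms over all places gives $\Ht\ll(\covol\fa)^{O(1)}$. This proves \eqref{eq_claim}.
\end{proof}

\subsection{Modifications at infinity}

In this subsection $g$ is fixed and omitted from the notation. All estimates are uniform in $g$. For $z\in Z_\varnothing(\Q)$, let $\tau=\tau(z)$ be the real coweight with $\alpha_i(\tau)=\deg T_{\alpha_i,z}$ for $1\le i\le7$. Put $\tau_i=\alpha_i(\tau)$ for all $i\in I$. Then $\deg T_{\alpha,z}=\alpha(\tau)+O(1)$ for every root $\alpha$. If $z_J$ is the image of $z$ in $Z_J$, then
\begin{equation}\label{eq_heights}
\log\Ht(z)=\log\Ht(z_J)+\sum_\alpha\alpha(\tau)+O(1),
\end{equation}
where $\alpha$ runs over the positive roots of the system with basis $\{\alpha_j\}_{j\in J}$. There is also an exact sequence
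\begin{equation}\label{eq_conormal}
0\to N_{z_J}\to N_z\to T_z^*(Z_\varnothing/Z_J).
\end{equation}

A fibre of $Z_\varnothing\to Z_J$ with a rational point is a split flag variety. By compactness, its metrics are within bounded factors of the standard ones translated by an adelic group element. So we can apply reduction theory \cite{Bor69} to it. There is a rational point in the fibre with $\tau_j\le O(1)$ for all $j\in J$, which we call \emph{reduced}. For each $C$, there are only $O_C(1)$ rational points with $\tau_j\le C$ for all $j\in J$.

Suppose that $\tau_i(z)>0$. To \emph{fire} $i$ is to replace $z$ by a rational point $z'$ of the same fibre of $\pi_i$ at which $\tau_i$ is minimal.

\begin{lemma}\label{lem_fire}
\begin{enumerate}
\item For $t\geq0$, a fibre of $\pi_i$ has $O(e^t)$ rational points with $\tau_i\le t$.
\item If $z'$ is obtained from $z$ by firing $i$, then $\tau(z')=\tau-r\alpha_i^\vee+O(1)$ for some $r$ with $\tau_i/2\le r\le\tau_i$. Moreover,
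\[ \Phi(z')\le\Phi(z)-\tau_i+O(1). \]
\end{enumerate}
\end{lemma}

\begin{proof}
The rational points of the fibre correspond to primitive vectors $\pm w$ in a plane lattice of covolume 1, and $\tau_i=2\log\|w\|+O(1)$. This gives (1). It also gives $-\tau_i-O(1)\le\tau_i(z')\le O(1)$. A line bundle of degree zero on the fibres of $\pi_i$ descends, so $\tau(z')-\tau$ is a multiple of $\alpha_i^\vee$ up to $O(1)$. This proves the first part of (2).

By \eqref{eq_heights}, $\log\Ht$ changes by $\tau_i(z')-\tau_i+O(1)$. By \eqref{eq_conormal},
\[ \nu(N_{z'})\ll\nu(N_{\pi_iz})\,e^{-\tau_i(z')}\ll\nu(N_z)\,e^{-\tau_i(z')}. \]
Adding these estimates gives the inequality for $\Phi$.
\end{proof}

Put $\psi(\tau)=\sum_{\alpha>0}\max(\alpha(\tau),0)$, the sum being over the positive roots of $E_7$.

\begin{lemma}\label{lem_flags}
For $\eta>0$, a fibre of $Z_\varnothing\to Z^\hs$ has $O_\eta(e^{(1+\eta)t})$ rational points with $\psi(\tau)\le t$.
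\end{lemma}

\begin{proof}
Let $i\ne0$. The sum of the terms of $\psi$ with $\alpha\ne\alpha_i$ is convex and invariant under the reflection $s_i$. Firing $i$ moves $\tau$ to within $O(1)$ of the segment from $\tau$ to $s_i\tau$, and makes $\tau_i\le O(1)$. It therefore lowers $\psi$ by at least $\tau_i-O(1)$.

Let $f(t)$ be the number to be bounded; it vanishes for $t<0$. By Lemma \ref{lem_fire}(1), for every large $r_0$ we have
\[ f(t)\le O_{r_0}(1)+C\sum_{r\geq r_0}e^rf(t-r+C), \]
with $C$ independent of $r_0$. Choose $r_0$ so that $C\sum_{r\geq r_0}e^{r-(1+\eta)(r-C)}\le1/2$. The result follows by induction on $t$.
\end{proof}

\begin{lemma}\label{lem_game}
Let $\eta,C_1>0$. Suppose that $|\tau(z)|\le C_1a$, where $a$ is sufficiently large. Then a sequence of firings, of length bounded in terms of $\eta$ and $C_1$ alone, leads to a point with $\tau_i\geq-\eta a$ for $1\le i\le7$. Throughout the sequence, $|\tau|\le2C_1a$.
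\end{lemma}

\begin{proof}
We first consider exact reflections. We claim that any real coweight $\tau$ can be made dominant by a word of bounded length in $s_0,\dots,s_7$, in which $s_i$ is applied only when $\tau_i\geq0$.

Choose a Weyl chamber whose closure contains $\tau$. Choose an element $w$ of the affine Weyl group whose linear part carries the dominant chamber to this one, and whose translation part lies deep in the opposite chamber. Consider an affine root which is positive on the fundamental alcove and negative on its image under $w$. Its linear part is non-negative on $\tau$. So any reduced word for $w$ has the required property. There are finitely many chambers, and the claim follows.

Now play in rounds. In each round take this word for the current $\tau$, and go through its letters, firing $i$ if $\tau_i>0$ and doing nothing otherwise. Normalize the norm so that $|\alpha_i^\vee|^2=2$. If $\tau'=\tau-r\alpha_i^\vee$ with $\tau_i/2\le r\le\tau_i$, then
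\[ |\tau|^2-|\tau'|^2=2r(\tau_i-r)\geq2(\tau_i-r)^2=|\tau'-s_i\tau|^2. \]
For an actual firing this inequality holds up to an error $O(a)$.

Suppose that $|\tau|^2$ drops by at most $\epsilon^2a^2$ during a round. Then each firing in that round is within $2\epsilon a$ of a reflection. At an omitted letter, $|\tau_i|$ is at most a constant times the error accumulated so far. So the round ends within $C\epsilon a$ of the dominant chamber, with $C$ absolute. Such a round occurs among the first $C_1^2/\epsilon^2+1$. Taking $\epsilon$ small completes the proof.
\end{proof}

\subsection{Cutting off the cusp}\label{sec_cusp}

Let $(z,g)$ be a pair with $z\in Z^\theta(\Q)$ admissible, and choose a reduced flag $z_1$ above $z$. The \emph{depth} of the pair is the least integer $a\geq0$ such that $\tau_i(z_1)\geq-a$ for all $i\ne2$. The roots $\alpha_i$ with $i\neq2$ form a basis of the real root space. So for large $a$ we have $|\tau(z_1)|\le C_1a$, with $C_1$ absolute.

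\begin{lemma}\label{lem_gain}
We have $\Phi(z_1,g)\le\log\Ht(z,g)-a+O(1)$.
\end{lemma}

\begin{proof}
Let $\fn\subset\fk$ be the nilradical of the flag $z_1$. By Serre duality, $N_{z_1}$ is the space of Higgs fields with residue in $\fn$. Let $U$ be the span of its lattice vectors of length at most $c$, for a small constant $c$. Then $\nu(N_{z_1})\ll\nu(U)$ by \eqref{eq_mink}.

Consider a product of at most $133^2$ operators $\operatorname{ad}(\phi/du)$, where each $\phi$ is such a short vector. The value of its trace at each $u_j$ is a small rational number with bounded denominator. If $c$ is small enough, these values vanish, and so does the trace. These products span the non-unital associative algebra generated by $U$, which is therefore nilpotent. In particular, the residue map is injective on $U$, by (a).

We may assume $a>0$. Choose $i\ne2$ with $\tau_i<1-a$. Let $\fp$ be the maximal parabolic subalgebra of $\fk$ which contains the flag and whose Levi factor omits $\alpha_i$. By (c), $\Res U$ does not contain $\fn_\fp$.

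Now $\fn$ has a filtration, passing through $\fn_\fp$, whose quotients are lines indexed by the positive roots $\alpha$ of $K$. Their degrees are $-\alpha(\tau)+O(1)$. All these degrees are bounded below, and those occurring in $\fn_\fp$ are at least $a-O(1)$. The induced filtration on $\Res U$ misses at least one of the latter lines. Hence
\[ \log\nu(U)\le-\sum_\alpha\alpha(\tau)-a+O(1). \]
Together with \eqref{eq_heights}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_count}]
We begin with a crude construction. Let $(z,g)$ have depth at most $a$. By (b), the flags which do not map to the open orbit of $Z^\hs$ form a proper closed subset of bounded degree. In the coordinates given by reduction theory, choose a rational flag of bounded height outside this subset. It has $|\tau|\ll a+1$. Its image $z'\in Z^\hs$ lies in the open orbit. By \eqref{eq_heights} and Lemma \ref{lem_flags},
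\begin{equation}\label{eq_crude}
\Ht(z',g)\le Ye^{O(a+1)},\quad\text{and each $(z',g)$ arises from at most $e^{O(a+1)}$ points $z$.}
\end{equation}
By Proposition \ref{prop_open}(1), the pairs of bounded depth have mass $O(Y)$.

Now consider the pairs of a given large depth $a$. Apply Lemma \ref{lem_game} to $z_1$, obtaining a chain $z_1,\dots,z_l$. Let $z_0\in Z^\hs$ be the image of $z_l$. The \emph{type} of the chain consists of the following data:
\begin{itemize}
\item the indices $i_j$ that were fired, and the integers $t_j=\lceil\tau_{i_j}(z_j)\rceil$;
\item the integer $t=\lceil\psi(\tau(z_l))\rceil$;
\item the orbit $O$ containing $z_0$.
\end{itemize}
There are $a^{O(1)}$ types. Fix one, and put $s=t+\sum t_j$.

By Lemmas \ref{lem_fire}(1) and \ref{lem_flags}, each $(z_0,g)$ arises from $O(e^{s+C\eta a})$ points $z$. Since $\tau(z_l)$ is nearly dominant, $\sum_{\alpha>0}\alpha(\tau(z_l))\geq t-C\eta a-1$. So Lemmas \ref{lem_fire}(2) and \ref{lem_gain}, with \eqref{eq_heights} and \eqref{eq_conormal}, give
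\[ e^{\Phi(z_0,g)}\ll Ye^{-s-a+C\eta a}. \]
The constant $C$ here is absolute. We fix $\eta=1/(4C)$, which also fixes $n_0$. The product of the multiplicity and the bound for $e^\Phi$ is now $O(Ye^{-a/2})$. Note also that $\Ht(z_0,g)\ll Y$ and that, by \eqref{eq_mink},
\begin{equation}\label{eq_tangent}
\exp(\deg T_{z_0}O)=\Ht(z_0,g)\,e^{\deg N_{z_0}}\ll e^{\Phi(z_0,g)}.
\end{equation}
Let $c_1$ be as in Proposition \ref{prop_open}, and let $c_2>0$ be small. There are four cases.

\emph{Case 1: $O$ is open.} By Proposition \ref{prop_open}(1), each type contributes $O(Ye^{-a/2})$. The sum over types and depths is $O(Y)$.

\emph{Case 2: $O$ is not open and $a\geq c_2\log Y$.} By \eqref{eq_tangent} and Proposition \ref{prop_strata}, each type contributes $O(Y^{1+\epsilon}e^{-a/2})$. For small $\epsilon$, the sum is $O(Y)$.

\emph{Case 3: $O$ is not open, $a<c_2\log Y$, and $N_{z_0}$ has no non-zero vector of length at most $Y^{c_1/2}$.} Since $N_{z_0}\ne0$, the bound \eqref{eq_tangent} improves by a factor $Y^{-c_1/2}$. Proposition \ref{prop_strata} again gives a total of $O(Y)$.

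\emph{Case 4: $a<c_2\log Y$, and $N_{z_0}$ has such a vector.} This vector is a 1-form on $\cP$ with values in the bundle $\cE$ underlying $z_0$. Contracting it with $F(u)\partial_u$ gives a non-zero section of $\cE(\infty)$. By our choice of $n$, this section lies in $R_{z'}$, where $z'$ is as in \eqref{eq_crude}. Modifications at infinity do not change its values at the $u_j$. So $R_{z'}$ has a non-zero vector of length $O(Y^{c_1/2})$. By \eqref{eq_crude} and Proposition \ref{prop_open}(2), all these pairs together have mass $O(Y^{1-c_1+O(c_2)})$. This is $O(Y)$ if $c_2$ is small enough.
\end{proof}

\section{Plane quartic curves}\label{sec_quartics}

Fix $q$ as in the introduction. Let $E'$ be the curve $w^2=q(x,y)$, and let $E=\Pic^0E'$. Choose two integral binary cubic forms which complete $\partial_xq,\partial_yq$ to a basis over $\Q$. Let $B$ be the affine space of forms
\[ b=q+zb_3+z^2b_2+z^3b_1+z^4b_0, \]
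where $b_i$ is a binary form of degree $i$ and $b_3$ lies in the span of the two chosen forms. Scaling $z$ gives an action $(t,b)\mapsto t\cdot b$ of $\Gm$ on $B$. Its weights are $1,1,2,2,2,3,3,4$, with sum 18. The space $B$ is the negative weight part of the semiuniversal deformation of the simple elliptic singularity $w^2=q(x,y)$.

Let $\Delta$ be the discriminant, which has weight 36. Where $\Delta(b)\ne0$, we have a Jacobian $J_b$ and a del Pezzo surface $S_b:w^2=b(x,y,z)$. The surface contains $E'$ as the anticanonical curve $z=0$. Let $\Lambda_b\subset\Pic\overline S_b$ be the orthogonal complement of the canonical class; it is a root lattice of type $E_7$. Restriction to $E'$ defines a Galois-equivariant homomorphism $\kappa_b:\Lambda_b\to E$.

\begin{proposition}\label{prop_geometry}
\begin{enumerate}
\item The divisor $\Delta=0$ is reduced and irreducible, and its general point is a quartic with one node.
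\item The geometric monodromy group of $\Lambda_b$ is $W(E_7)$. For $b$ in a dense open set, $\kappa_b$ kills no root and has trivial stabilizer in $W(E_7)$. On such a set, the divisor $\sum_\alpha[\kappa_b(\alpha)]$, summed over roots, determines the $\Gm$-orbit of $b$ up to boundedly many possibilities.
\item At the generic point of $\Delta=0$, inertia acts through the reflection in a root $\alpha$. The point $\kappa(\alpha)$ meets $o$ to order exactly $\Delta^{1/2}$, and no root other than $\pm\alpha$ specializes to $o$.
\end{enumerate}
\end{proposition}

\begin{proof}
These facts are classical \cite{Mer82,FMW98}; we recall the reasons. Singularities can occur only in the chart $z=1$. Up to translation, $B$ consists of the curves obtained there by adding to $q$ an arbitrary polynomial of degree at most 3. These polynomials separate 2-jets at a point and 1-jets at two points, which gives (1).

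A general marked surface containing $E'$ is obtained by blowing up seven points on a plane model of $E'$. It is determined by the restriction map $\Pic\overline S\to\Pic\overline E{}'$, which can be any general homomorphism sending the anticanonical class to $\cO(1)$. Such homomorphisms form a torsor under the connected group $\Hom(\Lambda^\vee,E)$, which is isogenous to $\Hom(\Lambda,E)$. This gives (2).

In (3), $\alpha$ is the vanishing cycle. A root restricting trivially to $E'$ is effective up to sign on the resolution of the nodal surface, so it is $\pm\alpha$. Up to a constant, the logarithm of $\kappa(\alpha)$ is the integral of $dx\,dy/w$ over $\alpha$. In local coordinates the surface is $w^2=xy+t$, with $t$ a unit multiple of $\Delta$. The integral is then a unit multiple of $t^{1/2}$.
\end{proof}

\subsection{Construction of bundles}

Let $b$ be a point with $\Delta(b)\ne0$, over a field $k$ of characteristic 0. We recall what we need from \cite[\S2 and the proofs of Theorems 3.5 and 3.6]{Tho16}. These parts of that paper do not use the marked point.

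The theta group of $2\Theta$ on $J_b$ gives an extension $\widetilde V$ of $\Lambda_b/2\Lambda_b$ by $\{\pm1\}$. From it one obtains functorially a form $\fh_b$ of $\fh$, whose root vectors are indexed by lifts of the roots to $\widetilde V$. It comes with a maximal torus $T_b=\Hom(\Lambda_b,\Gm)$ and an involution $\theta_b$ which inverts $T_b$. Let $K_b$ be the connected fixed group of $\theta_b$. Then:
\begin{itemize}
\item $T_b\cap K_b=J_b[2]$;
\item $\operatorname{Lie}K_b$ acts non-trivially on the 8-dimensional space $H^0(J_b,2\Theta)$, and is therefore split;
\item the twist of $\operatorname{Lie}K_b$ by any class in the image of $J_b(k)/2J_b(k)\to H^1(k,J_b[2])$ is also split.
\end{itemize}

The homomorphism $\kappa_b$ defines a $T_b$-torsor $\cT_b$ on $E$ of degree zero, rigidified at $o$. There is a unique rigidified isomorphism $[-1]^*\cT_b\cong\cT_b^{-1}$. Together with $\theta_b$, it makes
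\[ \cE_b=\cT_b\times^{T_b}\fh_b \]
into an equivariant bundle. At each fixed point the involution acts by $-1$ on a Cartan subalgebra, so it has trace $-7$. The fibre at $o$ is $(\fh_b,\theta_b)$. The choice of the representation $H^0(J_b,2\Theta)$, rather than its dual, gives the reduction to $K$. We have thus defined a morphism $\{\Delta\ne0\}\to\cM^\theta$, with natural isomorphisms $\cE_{t\cdot b}\cong\cE_b$.

Let $b$ be as in Proposition \ref{prop_geometry}(2). Then $H^0(E,\cE_b)=\operatorname{Lie}T_b$, and the automorphism group of the underlying bundle is $T_b$. So the automorphism group of $\cE_b$ in $\cM^\theta$ is $J_b[2]$. Twisting gives an injection $x\mapsto\cE_{b,x}$ from $H^1(k,J_b[2])$ to the isomorphism classes of $\cM^\theta(k)$.

\begin{lemma}\label{lem_admissible}
There is a dense open subset of $B$ with the following property. If $b$ is a rational point of it and $J_b[2]$ is an irreducible Galois module, then $\cE_{b,x}$ is admissible for all but $O(1)$ elements $x\in\Sel_2J_b$.
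\end{lemma}

\begin{proof}
We have just checked (a). The twist of $\operatorname{Lie}K_b$ by a Selmer element is an inner form of $\mathfrak{sl}_8$ which is split at every place. It is therefore split, and there is a rational flag. The image of $B$ in $\cM^\theta$ has dimension 7, so it is dense. As $\cM_\varnothing$ is irreducible, the rest of (b) holds for general $b$.

By Lemma \ref{lem_special}, the set of geometric special parabolics of $\cE_b$ is finite. By constructibility its size is bounded. Suppose that (c) fails for the class of a cocycle $(x_\sigma)$. Then some special $\fp$ satisfies $x_\sigma\cdot{}^\sigma\fp=\fp$ for all $\sigma$. Its stabilizer in $J_b[2]$ is Galois-stable, so it is trivial or all of $J_b[2]$.

The weights of $J_b[2]$ on $\operatorname{Lie}K_b$ are the restrictions of the 63 positive roots, and none is trivial. But a finite group normalizing a proper parabolic subgroup centralizes a non-trivial torus. So the stabilizer is trivial, and $\fp$ determines the cocycle.
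\end{proof}

\subsection{Integral models}

Let $\lambda$ be the anticanonical bundle of $\cM^\theta$. Serre duality on $E$ exchanges the invariant and anti-invariant parts of cohomology, so $\lambda^2\cong\det R\Gamma(E,\cE)^{-1}$. Write $\cE_b=(\operatorname{Lie}T_b\otimes\cO)\oplus\cE_b'$, where $\cE_b'$ is the sum of the root line bundles. A fixed differential on $E$ trivializes the determinant of cohomology of the first summand. The canonical section of $\det R\Gamma(E,\cE_b')^{-1}$ therefore gives a section $s$ of $\lambda^2$ over $\{\Delta\ne0\}$. It is invariant under $\Gm$ and under $J_b[2]$.

\begin{proposition}\label{prop_nodal}
There is an open set $B^1\subset B$, with complement of codimension at least 2, such that:
\begin{enumerate}
\item the quartics over $B^1$ are smooth or have one node;
\item the family $\cE$ extends to $B^1$, together with the action of the 2-torsion of the relative generalized Jacobian;
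\item $s/\Delta$ trivializes $\lambda^2$ over $B^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R$ be the strict henselization of $B$ at the generic point of $\Delta=0$, and put $t=\Delta$. It suffices to construct a canonical extension over $R$. It will then descend to the Zariski local ring and spread out. Let $\sigma$ generate inertia, and let $\alpha$ be the vanishing root.

We first determine the action of $\sigma$ on $\fh_b$. In a suitable basis, the monodromy adds 1 to the first diagonal entry of the period matrix. This multiplies the second order theta function of index $\epsilon\in\{0,1\}^3$ by $i^{\epsilon_1}$. So $\sigma$ has order 4 on the theta group, and it fixes pointwise the preimage of $J_b[2]^\sigma$.

Thus $\fh_b$ becomes constant over $R'=R[t^{1/4}]$, and $\sigma$ acts on it through an element $h\in H$. This element lifts $s_\alpha$, commutes with $\theta_b$, and fixes the root vectors of all roots orthogonal to $\alpha$. Those roots generate the lattice $\alpha^\perp$, so $h$ lies in the subgroup $\SL_2$ attached to $\alpha$. The involution $\theta_b$ acts on this subgroup by inverse transpose. Hence $h$ is an element of order 4 in $\mathrm{SO}_2$. Let $\gamma:\Gm\cong\mathrm{SO}_2$ be the unique isomorphism such that $y=\gamma(t^{1/4})$ satisfies $h\,\sigma(y)=y$.

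The torsor $\cT$ extends over $R[t^{1/2}]$. On the special fibre $\alpha(\cT)$ is trivial, so the rigidification gives a reduction $\cT_1$ to $\ker\alpha$. The element $\sigma$ acts trivially on $\cT_1$, since it does so at $o$. Consider the \'etale local trivializations of $\cT$ which reduce to sections of $\cT_1$. Two of them differ by an element $c\,\alpha^\vee(c')$, with $c\in\ker\alpha$ and $c'\equiv1\bmod t^{1/2}$. Now $c$ commutes with $y$. Also $y^{-1}\alpha^\vee(c')y$ is integral, since conjugation by $y$ has eigenvalues $1,t^{\pm1/2}$ on $2\times2$ matrices.

The lattices $\mathrm{Ad}(y)(\fh\otimes\cO)$, taken in these trivializations, therefore glue to a bundle on $E_{R'}$. The trivializations can be chosen $\sigma$-invariant, and $h\sigma(y)=y$, so this bundle descends to $E_R$. It is preserved by the involution, since $\theta_b(y)=y$, and by $J_b[2]^\sigma\subset\ker\alpha$. This proves (1) and (2).

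The transition functions of the special fibre lie in the product of $\ker\alpha$ and a unipotent group. So the special fibre is an iterated extension of line bundles of degree zero. The Fourier--Mukai transform of the family is then finite and flat over $R$. Its Fitting divisor is $\mathcal D=7[o]+\sum_\beta[\kappa(\beta)]$, summed over all roots. We have $\lambda^2\cong\cO(\mathcal D)|_o$, and $s$ is the section defined by $\sum_\beta[\kappa(\beta)]$. By Proposition \ref{prop_geometry}(3), it vanishes to order $\frac12+\frac12=1$. Finally, $s$ does not vanish where $\Delta\neq0$, since a smooth del Pezzo surface has no effective root. This proves (3).
\end{proof}

At the remaining places we use cruder models, which need not have semistable reduction.

\begin{lemma}\label{lem_projective}
The rational map $B\dashrightarrow\cM^\theta$ factors through a morphism $Q\to\cM^\theta$, where $Q$ is a projective variety over $\Q$.
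\end{lemma}

\begin{proof}
Choose $b_0\in B^1(\Q)$, and put $k=\Q(B)$. The affine line over $k$ joining $b_0$ to the generic point lies in $B^1$. Restricting $\cE$ to this line and to the generic point of the $u$-line gives an $H$-torsor on the affine line over $k(u)$. In characteristic 0, every torsor on the affine line under a connected reductive group is constant \cite{RR84}. So the generic member of our family is equivariantly isomorphic to $\cE_{b_0}$ over $k(E)$.

It is therefore a subsheaf lying between $\cE_{b_0}(-D')$ and $\cE_{b_0}(D')$, for some invariant effective divisor $D'$. Let $D'$ vary with fixed degree. Consider all such subsheaves which have degree zero, are stable under the bracket and the involution, and have regular Killing form. They form a closed subscheme of a relative Quot scheme, which is projective. On each of them the Killing form is perfect, for degree reasons, so each is an $H$-bundle. Take $Q$ to be the closure of the image of $B$ in the \'etale double cover parametrizing reductions to $K$.
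\end{proof}

Choose $\cU\subset\cM^\theta$ containing the images of $B^1$ and $Q$, and choose $u_1,\dots,u_m$ as in \S\ref{sec_count}. Choose a non-zero multiple $\Delta'\in\Z[B]$ of $\Delta$ such that $B^\circ=\{\Delta'\ne0\}$ satisfies the following conditions:
\begin{itemize}
\item it lies in $B^1$ and in the open sets of Proposition \ref{prop_geometry} and Lemma \ref{lem_admissible};
\item it maps to $Q$;
\item the coordinates of weight 1 do not vanish on it, and the vector bundles $\cE_{u_j}$ are trivial over it.
\end{itemize}
Spread everything out over $\Z[1/S]$, where $S$ is a finite set of primes containing 2.

For $b\in B(\Z)$ with $\Delta'(b)\ne0$, put
\[ \Sigma(b)=S\cup\{p\notin S:b\bmod p\notin B^1\},\qquad M(b)=\prod_{p\in\Sigma(b)}|\Delta'(b)|_p^{-1}. \]
Let $r(b)$ be the number of primes with $p^2\mid\Delta(b)$. Let $\Sel^\flat J_b\subset\Sel_2J_b$ be the subgroup of classes which are trivial at these primes, at the primes of $\Sigma(b)$, and at infinity. Each odd prime imposes a condition of index at most $2^6$, and each prime of $\Sigma(b)\smallsetminus S$ divides $M(b)$. Hence
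\begin{equation}\label{eq_index}
\#\Sel_2J_b\ll2^{6r(b)}M(b)^6\,\#\Sel^\flat J_b.
\end{equation}

Call $b$ \emph{minimal} if it is not of the form $d\cdot b'$ with $b'$ integral and $d>1$ an integer. For $2\le L\le X$, let $\mathcal B(X,L)$ be the set of minimal $b\in B(\Z)\cap B^\circ(\Q)$ such that $J_b[2]$ is irreducible and
\[ \hgt b\le X,\qquad M(b)\le L,\qquad |\Delta'(X^{-1}\cdot b)|\geq L^{-1}. \]

\begin{theorem}\label{thm_selmer}
We have $\sum_{b\in\mathcal B(X,L)}\#\Sel^\flat J_b\ll X^{18}L^C$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem_admissible}, we need only count those $(b,x)$ for which $\cE_{b,x}$ is admissible. We choose a local model of $\cE_{b,x}$ at each place.

Suppose that $p\notin\Sigma(b)$, so that $b\in B^1(\Z_p)$. If $p^2\mid\Delta(b)$, then $x$ is trivial at $p$. Otherwise the quartic is regular over $\Z_p$ with geometrically integral special fibre. Then the N\'eron model has connected special fibre, so $J_b(\Q_p^{\rm nr})$ is 2-divisible and $x$ is unramified. In both cases Proposition \ref{prop_nodal}(2) lets us twist the $\Z_p$-model $\cE_b$ by $x$.

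At $p\in\Sigma(b)$ the class $x$ is trivial, and we use the image of $b$ in $Q(\Q_p)$. At infinity $x$ is also trivial, and we use the image of $X^{-1}\cdot b$ in $Q(\R)$.

The fibres of $\cE_{b,x}$ at the $u_j$ have good reduction outside $S$. They therefore belong to a finite set of $\Q$-forms of $\fh$, and we may assume that they are fixed. Use these forms to define $G$ and $Z^\theta$. A rational framing gives a point $z\in Z^\theta(\Q)$. Framings of the local models give $g\in G(\A)$. They can be chosen so that $g^{-1}z$ lies in a fixed compact set, because the sets $B^1(\Z_p)$ and $Q(\Q_v)$ are compact, and because integral framings exist at almost all $p$ by Lang's theorem.

We compute $\Ht(z,g)^2$ using the section $s/\Delta$ of $\lambda^2$. At $p\notin\Sigma(b)$ it generates the lattice given by our model, by Proposition \ref{prop_nodal}(3). It is also a nowhere vanishing section over $B^\circ$ of the line bundle pulled back from $Q$. So at $p\in\Sigma(b)$ the inverse of its norm is at most $C_p|\Delta'(b)|_p^{-C}$, with $C_p=1$ for almost all $p$. At infinity, $s$ is $\Gm$-invariant and $\Delta$ has weight 36, so the inverse of the norm is $O(X^{36}L^C)$. Thus
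\[ \Ht(z,g)\ll X^{18}L^C. \]

Next we check that $g$ is $X$-moderate, for a suitable $C_0$. Identify $\cE_{b,x}$ with $\cE_b$ over $\overline\Q$, and use the trivializations of the $\cE_{u_j}$ over $B^\circ$. The norms defined by our models differ from the coordinate norms by factors at most $C_p|\Delta'(b)|_p^{-C}$ above $p$, and $O(X^C)$ above infinity. Indeed, the identifications involved, including the action of $J_b[2]$, are given by matrices integral over the coordinate ring of $B^\circ$. At infinity we also use the algebraic isomorphism $\cE_b\cong\cE_{X^{-1}\cdot b}$. The product formula now shows that every non-zero vector has length $\gg X^{-C}$.

These estimates persist when $g$ is multiplied by an element of a fixed compact neighbourhood of 1 in $G(\A)$. The stabilizer of $z$ has order at most 64, so each $(b,x)$ gives a set of pairs of mass $\gg1$. The sets attached to $(b,x)$ and $(b',x')$ meet only if $\cE_{b,x}\cong\cE_{b',x'}$. For given $(b,x)$ this leaves $O(1)$ choices of $(b',x')$, by Proposition \ref{prop_geometry}(2), minimality, and the injectivity of twisting. The result now follows from Theorem \ref{thm_count}.
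\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

\begin{lemma}\label{lem_sieve}
Let $2\le L\le X$. Among the minimal $b\in B(\Z)$ with $\hgt b\le X$ and $\Delta(b)\ne0$, all but $O(X^{18}L^{-c})$ lie in $\mathcal B(X,L)$ and satisfy $r(b)\le\log L$.
\end{lemma}

\begin{proof}
All sides of our box have length at least $X$. So a congruence condition of modulus at most $X$ holds with frequency bounded by a constant times its density. The conditions that $\Delta'(b)\neq0$ and that $J_b[2]$ is irreducible fail with frequency $O(X^{-c})$. This follows from Proposition \ref{prop_geometry}(2) and the quantitative Hilbert irreducibility theorem \cite{Coh81}. The archimedean condition fails with frequency $O(L^{-c})$.

Consider $M(b)$. The complement of $B^1$ has codimension at least 2. By the geometric sieve \cite{Bha14}, $\Sigma(b)$ contains a prime larger than $L^{1/2}$ with frequency $O(L^{-c})$. If it does not, and $M(b)>L$, then $M(b)$ has a divisor $d$ with $L^{1/2}<d\le L$.

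Let $\varrho(d)$ be the density of the condition $d\mid M(b)$; it is multiplicative in $d$. We have $\varrho(p^j)\ll p^{-cj}$, because $\Delta'$ is a non-zero polynomial. We also have $\varrho(p^j)\ll p^{-2}$. So $\sum_d\varrho(d)d^{c'}$ converges for some $c'>0$, and $\sum_{d>L^{1/2}}\varrho(d)\ll L^{-c'/2}$.

Finally consider $r(b)$. For $j\geq1$, only $O(j)$ primes larger than $X^{1/(2j)}$ divide $\Delta(b)$. Since $\Delta$ is squarefree, the condition $p^2\mid\Delta(b)$ has density $O(p^{-2})$. So it holds for $j$ of the smaller primes with frequency $O(C^j/j!)$. Take $j$ to be a small multiple of $\log L$.
\end{proof}

We first bound the number of minimal $b$ with $\hgt b\le X$ and $\#\Sel_2J_b\geq t$. The field $\Q(J_b[2])$ has bounded degree and discriminant $O(X^C)$. The trivial bound for its class number gives $\#\Sel_2J_b\ll X^C$. So we may assume that $t$ is large and that $t\ll X^C$.

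Put $L=t^\epsilon$, with $\epsilon>0$ so small that $L\le X$. By Lemma \ref{lem_sieve}, \eqref{eq_index} and Theorem \ref{thm_selmer}, the number in question is
\[ \ll X^{18}L^{-c}+X^{18}L^C/t. \]
For small $\epsilon$ this is $O(X^{18}t^{-\delta})$, with $\delta>0$. A general integral $b$ with $\Delta(b)\ne0$ has the form $d\cdot b'$, with $b'$ minimal and $J_b\cong J_{b'}$. Since $\sum d^{-18}$ converges, the same bound holds without the assumption of minimality.

It remains to pass from $B$ to $\mathcal F_q$. Let $f\in\mathcal F_q$ have height at most $X$, and let $f_3$ be its coefficient of $z$. There is an integer $e\geq1$, depending only on $q$, such that
\[ ef_3=a_1\partial_xq+a_2\partial_yq+b_3. \]
Here $a_1,a_2$ are integers of size $O(X)$, and $b_3$ is an integral combination of our two chosen cubic forms. Then $b=f(x-a_1z,y-a_2z,ez)$ lies in $B(\Z)$, has height $O(X)$, and defines the same curve as $f$. The triple $(b,a_1,a_2)$ determines $f$, so each $b$ arises from $O(X^2)$ forms $f$. This gives the bound $O(X^{20}t^{-\delta})$.

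The assertions about the rank follow from the inequality $2^{\operatorname{rank}J_f(\Q)}\le\#\Sel_2J_f$. \qed

\begin{thebibliography}{FMW98}
\small
\bibitem[BaS15]{BaS15} V. Balaji and C. S. Seshadri, Moduli of parahoric $\mathcal G$-torsors on a compact Riemann surface, \emph{J. Algebraic Geom.} 24 (2015).
\bibitem[Bha14]{Bha14} M. Bhargava, The geometric sieve and the density of squarefree values of invariant polynomials, arXiv:1402.0031.
\bibitem[BG13]{BG13} M. Bhargava and B. H. Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, arXiv:1208.1007.
\bibitem[BS15]{BS15} M. Bhargava and A. Shankar, Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves, \emph{Ann. of Math.} 181 (2015).
\bibitem[BSW26]{BSW26} M. Bhargava, A. Shankar and X. Wang, Geometry-of-numbers methods over global fields II: Coregular representations, arXiv:2604.16978.
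\bibitem[Bor69]{Bor69} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
\bibitem[Coh81]{Coh81} S. D. Cohen, The distribution of Galois groups and Hilbert's irreducibility theorem, \emph{Proc. London Math. Soc.} 43 (1981).
\bibitem[DGH21]{DGH21} V. Dimitrov, Z. Gao and P. Habegger, Uniformity in Mordell--Lang for curves, \emph{Ann. of Math.} 194 (2021).
\bibitem[FMW98]{FMW98} R. Friedman, J. W. Morgan and E. Witten, Principal $G$-bundles over elliptic curves, \emph{Math. Res. Lett.} 5 (1998).
\bibitem[GSS12]{GSS12} Q. R. Gashi, T. Schedler and D. Speyer, Looping of the numbers game and the alcoved hypercube, \emph{J. Combin. Theory Ser. A} 119 (2012).
\bibitem[Gin01]{Gin01} V. Ginzburg, The global nilpotent variety is Lagrangian, \emph{Duke Math. J.} 109 (2001).
\bibitem[Hei10]{Hei10} J. Heinloth, Uniformization of $\mathcal G$-bundles, \emph{Math. Ann.} 347 (2010).
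\bibitem[KT07]{KT07} D. Kleinbock and G. Tomanov, Flows on $S$-arithmetic homogeneous spaces and applications to metric Diophantine approximation, \emph{Comment. Math. Helv.} 82 (2007). The result used is numbered Theorem 8.3 in arXiv:math/0506510.
\bibitem[Kot88]{Kot88} R. Kottwitz, Tamagawa numbers, \emph{Ann. of Math.} 127 (1988).
\bibitem[Lag22]{Lag22} J. Laga, The average size of the 2-Selmer group of a family of non-hyperelliptic curves of genus 3, \emph{Algebra Number Theory} 16 (2022).
\bibitem[Lag24]{Lag24} J. Laga, Graded Lie algebras, compactified Jacobians and arithmetic statistics, arXiv:2204.02048.
\bibitem[LR25]{LR25} J. Laga and B. Romano, Families of curves in Vinberg representations, arXiv:2508.09607.
\bibitem[Lau88]{Lau88} G. Laumon, Un analogue global du c\^one nilpotent, \emph{Duke Math. J.} 57 (1988).
\bibitem[Loo76]{Loo76} E. Looijenga, Root systems and elliptic curves, \emph{Invent. Math.} 38 (1976).
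\bibitem[Lur01]{Lur01} J. Lurie, On simply laced Lie algebras and their minuscule representations, \emph{Comment. Math. Helv.} 76 (2001).
\bibitem[M\'er82]{Mer82} J.-Y. M\'erindol, Les singularit\'es simples elliptiques, leurs d\'eformations, les surfaces de del Pezzo et les transformations quadratiques, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).
\bibitem[Moz90]{Moz90} S. Mozes, Reflection processes on graphs and Weyl groups, \emph{J. Combin. Theory Ser. A} 53 (1990).
\bibitem[RR84]{RR84} M. S. Raghunathan and A. Ramanathan, Principal bundles on the affine line, \emph{Proc. Indian Acad. Sci. Math. Sci.} 93 (1984).
\bibitem[RT18]{RT18} B. Romano and J. A. Thorne, On the arithmetic of simple singularities of type $E$, \emph{Res. Number Theory} 4 (2018).
\bibitem[San81]{San81} J.-J. Sansuc, Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres, \emph{J. reine angew. Math.} 327 (1981).
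\bibitem[SW18]{SW18} A. Shankar and X. Wang, Rational points on hyperelliptic curves having a marked non-Weierstrass point, \emph{Compos. Math.} 154 (2018).
\bibitem[Tho15]{Tho15} J. A. Thorne, $E_6$ and the arithmetic of a family of non-hyperelliptic curves of genus 3, \emph{Forum Math. Pi} 3 (2015).
\bibitem[Tho16]{Tho16} J. A. Thorne, Arithmetic invariant theory and 2-descent for plane quartic curves, with an appendix by T. Kaletha, arXiv:1607.08816.
\bibitem[Var04]{Var04} Y. Varshavsky, Moduli spaces of principal $F$-bundles, \emph{Selecta Math.} 10 (2004).
\bibitem[Wei82]{Wei82} A. Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.
\end{thebibliography}

\end{document}
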